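\documentclass{llncs}
\usepackage{times}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{An Entropy Attack on the Erd\H{o}s Discrepancy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured that the sums $x_d+x_{2d}+\dots+x_{kd}$ cannot stay within
any bound $C$ when $(x_n)$ is an infinite $\pm1$ sequence. Konev and Lisitsa
confirmed this for $C=2$ with a $13$~GB certificate showing that the bound is
always exceeded within $1161$ terms. Tao then proved it for all $C$, using deep
results on multiplicative functions. We give a short human proof for $C=2$,
which works unchanged for all $C$. It consists of one entropy estimate and two
incompatible bounds on a measure on the circle. From analytic number theory it
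needs only the classical equidistribution theorems for primes. The proof shows
that some finite length forces the bound to be exceeded, but it does
\emph{not} recover the value $1161$.
\end{abstract}

\section{Introduction}
Discrepancy theory asks how evenly a set can be coloured with $+1$ and $-1$ when
the two colours have to balance on many subsets at
once~\cite{Chazelle,Matousek}. For the arithmetic progressions in
$\{1,\dots,l\}$, Roth~\cite{Roth} showed that an imbalance of order $l^{1/4}$ is
unavoidable. Homogeneous progressions $d,2d,\dots,kd$ are much easier to balance.
Define the \emph{discrepancy} of a $\pm1$ sequence $x_1,\dots,x_l$ to be
$$
\max_{kd\le l}\Bigl|\sum_{i=1}^k x_{id}\Bigr|,
$$
and that of an infinite sequence to be the supremum over all $k$ and $d$.
There are sequences whose discrepancy grows only logarithmically with their
length~\cite{BCC}. Erd\H{o}s~\cite{Erdos} conjectured that no infinite sequence
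has discrepancy bounded by a constant $C$.

The case $C=1$ can be settled by hand; see also~\cite{Mathias}. For $C=2$ the
Polymath5 project~\cite{Polymath} found sequences of length $1124$. Konev and
Lisitsa~\cite{KL14} used SAT solvers to reach length $1160$ and to prove that
$1161$ is impossible (their Theorem~1), from which they deduced the conjecture
for $C=2$ (their Corollary~1). They later reduced the size of the
certificate~\cite{KL15}. In~\cite{KL14} they pose the problem of finding a
compact proof that a person can follow.

The simplest human proof known to us, even for $C=2$, is Tao's proof of the whole
conjecture~\cite{TaoEDP}; see also the account in~\cite{Sound}. It has three
parts. A Fourier argument from Polymath5 reduces the problem to random completely
multiplicative functions. The logarithmically averaged Elliott conjecture, proved
in~\cite{TaoElliott}, shows that these must resemble twisted Dirichlet
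characters. A further analysis excludes such functions. The second part rests on
the short interval theorems of Matom\"aki, Radziwi{\l}{\l} and Tao~\cite{MR,MRT},
together with the circle method, concentration of measure and the entropy
decrement argument.

In this paper we prove that for each $C$ the sequences of discrepancy at most $C$
have bounded length. Of the tools just listed we keep only the entropy decrement,
in a reduced form that is proved in full below. Multiplicative functions play no
role in the proof. We fall short of Theorem~1 of~\cite{KL14} in one respect: our
bound on the length is not explicit, so the number $1161$ still depends on the
computer proof. Their Corollary~1 is obtained in full, as is the conjecture for
every other $C$.

Several of the ideas are borrowed. The entropy decrement argument is
Tao's~\cite{TaoElliott}, and Tao and Ter\"av\"ainen~\cite{TT} showed that it works
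at almost all scales. Averaging over a large multiplicative box of common
differences comes from the Polymath5 reduction, and the use of second moments of
short sums follows~\cite{TaoEDP}. That averaging over prime dilates leaves only
rational frequencies is a theme of Frantzikinakis and Host~\cite{FH} and
of~\cite{TT}; Frantzikinakis~\cite{Fr} applied related structure theory to
weighted discrepancy problems. Our last step, in which each power of a fixed
prime makes a contribution, is modelled on the example in~\cite{BCC} and its
treatment in~\cite{TaoEDP}. What appears to be new is to apply entropy directly
to the discrepancy constraint, and to finish by estimating the mean denominator
of a frequency from both sides.

\section{Spectral Encoding}
We encode a supposed counterexample as a probability measure on
$\T=\mathbb{R}/\Z$. Throughout, $p$ denotes a prime, logarithms are natural and
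$e(\theta)=e^{2\pi i\theta}$.

A discrepancy bound controls sums with step $p$ only when they start at a multiple
of $p$. We first show that, for most primes, it controls them at most other
starting points too. Otherwise a block of the sequence would reveal too much
about its own position modulo the primes.

We use the basic properties of Shannon entropy $H$~\cite[Ch.~2]{CT}: the chain
rule, subadditivity, the fact that conditioning cannot increase entropy, and the
bound $\log s$ for a variable with at most $s$ values.

\begin{proposition}\label{prop:entropy}
Let $K,r$ be positive integers and let $(y_n)_{n\in\Z}$ be a $\pm1$ sequence with
a period $m$ that is divisible by every prime $p\le2^r$. Put
$$
S_p(n)=y_n+y_{n+p}+\dots+y_{n+(K-1)p}.
$$
Suppose that $|S_p(n)|\le B$ whenever $p\le 2^r$ and $p\mid n$. If $\beta_p$ is
the proportion of residues $n$ modulo $m$ with $|S_p(n)|>B$, then
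$$
\sum_{p\le2^r}\frac{\beta_p}{p}\le2K.
$$
\end{proposition}
\begin{proof}
Choose $N$ uniformly from $\Z/m\Z$. For $0\le i\le r$ let
$$
W_i=(y_{N+1},\dots,y_{N+K2^i}),\qquad R_i=(N\bmod p)_{p\le2^i},\qquad
\eta_i=\frac{H(W_i\mid R_i)}{K2^i}.
$$
Then $0\le\eta_i\le\log2<1$.

Fix $i\ge1$. The two halves of $W_i$ are the block $W_{i-1}$ taken at $N$ and at
$N+K2^{i-1}$. Both of these points are uniformly distributed, and the residues of
either one determine those of the other. By subadditivity,
\begin{equation}\label{eq:halves}
H(W_i\mid R_{i-1})\le2H(W_{i-1}\mid R_{i-1}).
\end{equation}

Let $P_i$ be the set of primes in $(2^{i-1},2^i]$, and let $p\in P_i$. As
$Kp\le K2^i$, the block $W_i$ determines the set
$$
A_p=\{a\in\{1,\dots,p\}: |S_p(N+a)|>B\},
$$
whose expected size is $p\beta_p$. The one value of $a$ with $p\mid N+a$ lies
outside $A_p$. So, once $W_i$ is known, $N\bmod p$ has at most $p-|A_p|$ possible
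values. Using $\log(1-u)\le-u$ we get
$$
H(N\bmod p\mid W_i)\le\E\log(p-|A_p|)\le\log p-\beta_p.
$$
Put $Z=(N\bmod p)_{p\in P_i}$, so that $R_i=(R_{i-1},Z)$. The last inequality and
the Chinese remainder theorem give, respectively,
$$
H(Z\mid W_i,R_{i-1})\le\sum_{p\in P_i}(\log p-\beta_p),\qquad
H(Z\mid R_{i-1})=\sum_{p\in P_i}\log p.
$$
Expanding $H(W_i,Z\mid R_{i-1})$ by the chain rule in both orders and
using~(\ref{eq:halves}), we find
\begin{align*}
H(W_i\mid R_i)&=H(W_i\mid R_{i-1})+H(Z\mid W_i,R_{i-1})-H(Z\mid R_{i-1})\\
&\le2H(W_{i-1}\mid R_{i-1})-\sum_{p\in P_i}\beta_p.
\end{align*}
Divide by $K2^i$. Since $2^i<2p$ for $p\in P_i$, this yields
$\sum_{p\in P_i}\beta_p/p\le2K(\eta_{i-1}-\eta_i)$. Now sum over
$i=1,\dots,r$.\qed
\end{proof}

The measure is supplied by Herglotz's theorem~\cite[Ch.~I]{Katz}. Call
$\gamma:\Z\to\mathbb{R}$ \emph{positive definite} if
$\sum_{j,k}c_j\bar c_k\gamma(j-k)\ge0$ for all finitely supported complex
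sequences $(c_j)$. The theorem says that if also $\gamma(0)=1$, then
$\gamma(h)=\int e(h\theta)\,d\sigma(\theta)$ for some Borel probability measure
$\sigma$ on $\T$. We write
$$
G_K(\theta)=\Bigl|\sum_{j=0}^{K-1}e(j\theta)\Bigr|^2.
$$

\begin{proposition}\label{prop:encoding}
Suppose that there are arbitrarily long $\pm1$ sequences of discrepancy at most
$C$. Then there is a probability measure $\sigma$ on $\T$, with real Fourier
coefficients $\gamma(h)=\int e(h\theta)\,d\sigma(\theta)$, such that for all
positive integers $K,r,d,h$
\begin{gather}
\sum_{p\le2^r}\frac1p\int G_K(p\theta)\,d\sigma(\theta)
\le9C^2\sum_{p\le2^r}\frac1p+2K^3,\label{eq:A}\\
1-\gamma(dh)\ge\frac{1-\gamma(h)}{d}.\label{eq:B}
\end{gather}
\end{proposition}
\begin{proof}
For each $Q=t!$ choose $x_1,\dots,x_Q$ of discrepancy at most $C$, and extend it
to $\Z$ with period $Q$. For each divisor $D$ of $Q$ put
$$
\gamma_{Q,D}(h)=\frac DQ\sum_{n=1}^{Q/D}x_{Dn}\,x_{D(n+h)}.
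$$
This function takes values in $[-1,1]$ and equals $1$ at $h=0$. It is positive
definite, because $\sum_{j,k}c_j\bar c_k\gamma_{Q,D}(j-k)$ is the mean over $n$ of
$|\sum_jc_jx_{D(n+j)}|^2$. Write $\E_{D\mid Q}$ for the uniform average over the
divisors of $Q$. By a diagonal argument we may let $Q\to\infty$ along a
subsequence on which
$$
\gamma(h)=\lim_Q\,\E_{D\mid Q}\,\gamma_{Q,D}(h)
$$
exists for every $h\in\Z$. Herglotz's theorem now provides $\sigma$.

Fix $d$, and let $v_p$ denote the exponent of $p$ in an integer. For large $t$,
the divisors of $Q/d$ make up a proportion
$$
\prod_{p\mid d}\Bigl(1-\frac{v_p(d)}{v_p(Q)+1}\Bigr)
$$
of the divisors of $Q$, and this tends to $1$. Their multiples by $d$ are also
divisors of $Q$ and are equally numerous. Hence
\begin{equation}\label{eq:dilate}
\gamma(h)=\lim_Q\,\E_{D\mid Q/d}\,\gamma_{Q,D}(h)
=\lim_Q\,\E_{D\mid Q/d}\,\gamma_{Q,dD}(h).
\end{equation}

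To prove~(\ref{eq:A}), take $d=K\cdot(2^r)!$ and $D\mid Q/d$. The sequence
$y_n=x_{Dn}$ has period $m=Q/D$, a multiple of $d$. If $p\le2^r$ and $p\mid n$,
then $S_p(n)$ is a sum of $K$ consecutive terms of $(x_{pDj})_{j\in\Z}$. That
sequence has period $m/p\ge K$, and its partial sums over $j=1,\dots,k$ are at
most $C$ in absolute value for $k\le m/p$. The $K$ terms either lie in one period,
or form the end of one period and the beginning of the next. So
$|S_p(n)|\le2C+C$, and Proposition~\ref{prop:entropy} applies with $B=3C$. Since
$|S_p(n)|\le K$ for all $n$,
$$
\sum_{0\le j,k<K}\gamma_{Q,D}\bigl((j-k)p\bigr)
=\frac1m\sum_{n=1}^mS_p(n)^2\le9C^2+K^2\beta_p.
$$
Divide by $p$ and sum over $p\le2^r$; the terms $K^2\beta_p/p$ add up to at most
$2K^3$. Then average over $D$ and pass to the limit using~(\ref{eq:dilate}). This
gives~(\ref{eq:A}), because
$\sum_{j,k}\gamma((j-k)p)=\int G_K(p\theta)\,d\sigma(\theta)$.

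To prove~(\ref{eq:B}), take any $d$ and $D\mid Q/d$. In the identity
$$
1-\gamma_{Q,D}(dh)=\frac DQ\sum_{n=1}^{Q/D}\bigl(1-x_{Dn}\,x_{D(n+dh)}\bigr)
$$
every summand is non-negative. The terms with $d\mid n$ alone contribute
$(1-\gamma_{Q,dD}(h))/d$. Average over $D$ and use~(\ref{eq:dilate}) again.\qed
\end{proof}

\section{Results}
We show that no probability measure satisfies both (\ref{eq:A}) and~(\ref{eq:B}).
For $\theta\in\T$ let $q(\theta)$ be the denominator of $\theta$ in lowest terms,
with $q(0)=1$ and with $q(\theta)=\infty$ for irrational $\theta$. The first
inequality will make the mean of $q(\theta)$ finite, and the second will make it
infinite.

We need two classical theorems. For a continuous function $g$ on $\T$, the mean of
$g(p\theta)$ over the primes $p\le X$ converges, as $X\to\infty$, to
\begin{equation}\label{eq:primes}
\bar g(\theta)=
\begin{cases}
\displaystyle\int_0^1g(\alpha)\,d\alpha&\text{if $\theta$ is irrational,}\\[8pt]
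\displaystyle\frac1{\varphi(q)}\sum_{1\le a\le q,\ (a,q)=1}g(a/q)\quad
&\text{if $q(\theta)=q<\infty$.}
\end{cases}
\end{equation}
Here $\varphi$ is Euler's function. The first case is Vinogradov's
equidistribution theorem~\cite[Ch.~XI]{Vin}, and the second is the prime number
theorem for arithmetic progressions~\cite{IK}. No uniformity in $\theta$ is
required. The weights $1/p$ decrease and have a divergent sum, so by partial
summation the means weighted by $1/p$ have the same limit.

\begin{proposition}\label{prop:finite}
If $\sigma$ satisfies~(\ref{eq:A}), then $\sigma$ is concentrated on the non-zero
rational points of $\T$, and $\int q(\theta)\,d\sigma(\theta)<\infty$.
\end{proposition}
\begin{proof}
Divide~(\ref{eq:A}) by $\sum_{p\le2^r}1/p$ and let $r\to\infty$ with $K$ fixed. As
$0\le G_K\le K^2$, bounded convergence and~(\ref{eq:primes}) give
$\int\bar G_K\,d\sigma\le9C^2$ for every $K$. By Fatou's lemma,
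$$
\int F\,d\sigma\le9C^2,\qquad\text{where}\quad
F(\theta)=\liminf_{J\to\infty}\frac1J\sum_{K=1}^J\bar G_K(\theta).
$$
We have $\bar G_K(0)=K^2$, and $\bar G_K(\theta)=K$ for irrational $\theta$. Thus
$F$ is infinite at these points, and together they carry no mass. If
$q(\theta)=q$ with $2\le q<\infty$, keeping only $a=1$ in~(\ref{eq:primes}) gives
$$
\bar G_K(\theta)\ge\frac{G_K(1/q)}{q}
=\frac{1-\cos(2\pi K/q)}{2q\sin^2(\pi/q)}
\ge\frac{q}{2\pi^2}\bigl(1-\cos(2\pi K/q)\bigr).
$$
The cosine has mean zero in $K$, so $F(\theta)\ge q(\theta)/(2\pi^2)$. Therefore
$\int q(\theta)\,d\sigma(\theta)\le18\pi^2C^2$.\qed
\end{proof}

\begin{proposition}\label{prop:infinite}
If $\sigma$ satisfies~(\ref{eq:B}) and is concentrated on the non-zero rational
points of $\T$, then $\int q(\theta)\,d\sigma(\theta)=\infty$.
\end{proposition}
\begin{proof}
For a positive integer $M$ put $u(M)=\sigma\{\theta:M\theta\ne0\}$. The mean of
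$e(Mh\theta)$ over $h=1,\dots,J$ tends to $1$ if $M\theta=0$ and to $0$ otherwise.
So, by bounded convergence,
$$
u(M)=\lim_{J\to\infty}\frac1J\sum_{h=1}^J\bigl(1-\gamma(Mh)\bigr),
$$
and~(\ref{eq:B}) implies $u(dM)\ge u(M)/d$ for all $d$ and $M$.

Almost every $\theta$ has $1<q(\theta)<\infty$, so we can fix a prime $p$ with
$c=\sigma\{\theta:p\mid q(\theta)\}>0$. Let $M_t$ be the largest divisor of $t!$
coprime to $p$. For rational $\theta$, $k\ge0$ and large $t$, we have
$p^kM_t\theta\ne0$ exactly when $p^{k+1}\mid q(\theta)$. Letting $t\to\infty$ in
$u(p^kM_t)\ge p^{-k}u(M_t)$ therefore gives
\begin{equation}\label{eq:tail}
\sigma\{\theta:p^{k+1}\mid q(\theta)\}\ge c\,p^{-k}\qquad(k\ge0).
\end{equation}
For any positive integer $q$, the sum of $p^k$ over those $k\ge0$ with
$p^{k+1}\mid q$ is less than $q$. Hence
$$
\int q(\theta)\,d\sigma(\theta)
\ge\sum_{k\ge0}p^k\,\sigma\{\theta:p^{k+1}\mid q(\theta)\}
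\ge\sum_{k\ge0}c=\infty,
$$
as claimed.\qed
\end{proof}

By Propositions~\ref{prop:finite} and~\ref{prop:infinite}, the measure described
in Proposition~\ref{prop:encoding} cannot exist. The hypothesis of that
proposition is therefore false, and we have proved the following.

\begin{theorem}\label{thm:main}
For every $C>0$ there is a length $l$ such that every $\pm1$ sequence of length
$l$ has discrepancy greater than $C$.
\end{theorem}

Applying the theorem to the first $l$ terms of an infinite sequence gives the
conjecture.

\begin{corollary}
Every infinite $\pm1$ sequence has infinite discrepancy. In particular,
Erd\H{o}s's conjecture is true for $C=2$.
\end{corollary}

\section{Discussion}
The proof is short because it uses the discrepancy bound at every stage.
In~\cite{TaoEDP} that bound is first traded for a large correlation of a
multiplicative function, and the short interval theorems are then needed to
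understand such correlations. Here the bound itself excludes residue classes in
Proposition~\ref{prop:entropy}, so no concentration inequality is required. It
also controls the rational frequencies in Proposition~\ref{prop:finite}, so these
never have to be matched with Dirichlet characters. On the other hand, the entropy
estimate relies on the sequence taking finitely many values, and we do not prove
Tao's extension to unit vectors in a Hilbert space.

Inequality~(\ref{eq:tail}) is sharp for the standard sequence of logarithmic
discrepancy~\cite{BCC}, in which $x_{3^kn}=\pm1$ according as
$n\equiv\pm1\pmod3$. Its terms with index divisible by exactly $3^k$ have density
$2\cdot3^{-k-1}$ and involve only frequencies with denominator $3^{k+1}$. So
equality holds with $p=3$ and $c=1$, and each power of $3$ adds the same amount to
the mean denominator.

For $C=2$, the least length $l$ allowed in Theorem~\ref{thm:main} is $1161$
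by~\cite{KL14}. Our argument does not show this. It passes to limits and uses
primes from arbitrarily many dyadic ranges, and we see no way to make it
quantitative with a bound near $1161$. A human proof of the exact threshold
remains, as far as we know, an open problem.

\end{document}
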